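\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\providecommand{\keywords}[1]{\paragraph{Keywords} #1}
\providecommand{\msc}[1]{\paragraph{Mathematics Subject Classification} #1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\prob}{\mathbb P}
\newcommand{\expec}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\sN}{\mathsf N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}
\numberwithin{equation}{section}

\title{The tube of typical trajectories for the Ising model on random regular graphs at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

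\begin{document}
\maketitle

\begin{abstract}
We determine the route by which the Ising model on a random $r$-regular graph with $n$ vertices passes from the minus phase to the plus phase under Glauber dynamics. The degree and the inverse temperature $\beta$ are fixed, with $\beta_c<\beta\le 1/(4\sqrt r)$, and the field is any field at which both phases exist. As $n\to\infty$, the local statistics during the crossover converge to a single deterministic curve. It consists of the two orbits by which the dynamics on the infinite tree leaves the unstable Gibbs state, the first one run backwards. This curve is not the curve of equilibria at fixed magnetization. The crossover lasts $(1+o(1))\lambda^{-1}\log n$, where $\lambda$ is the instability exponent of these orbits, and its duration has Gumbel fluctuations. The proof reduces the infinite-dimensional dynamics to one equation with exponentially fading memory.
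\end{abstract}

\keywords{Metastability, Ising model, random graphs, critical droplet, transition paths}

\msc{60K35, 82C20, 05C80}

\section{Introduction}

Below its critical temperature, an Ising ferromagnet prepared in the minus phase can resist a positive field for a very long time. When it finally gives way, it does so quickly. The pathwise approach to metastability~\cite{CGOV,OV} asks three questions about this event: when it happens, which critical droplet triggers it, and which tube of trajectories the system follows on its way.

Complete answers are known in two classical situations. On the complete graph the magnetization is itself a Markov chain~\cite{CGOV}. On finite lattices at vanishing temperature the route can be read off from the energy landscape~\cite{Sch,BC}. Neither simplification is available on a sparse graph at fixed temperature. There the magnetization is driven by the correlations between nearby spins, these are driven by correlations at larger distances, and the hierarchy does not close.

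The rigorous study of metastability for the Ising model on sparse random graphs was started by Dommers~\cite{Dom}. He showed that on a random $r$-regular graph in a small field the zero temperature energy barrier is $(r/2+O(\sqrt r))n$. He also asked what happens at fixed temperature, and what the critical droplet and the tube of typical trajectories look like. Bounds on the barrier were extended to the configuration model in~\cite{DHJN}. At fixed temperature, Can, van der Hofstad and Kumagai~\cite{CHK} analysed the annealed model and gave exponential lower bounds for the quenched one. Gheissari, Perkins and Yap~\cite{GPY} found the free energy and the local limit at fixed magnetization, up to the reconstruction threshold. Relaxation from configurations that already have a sufficient bias is treated in~\cite{GSS,PS}. The transition paths themselves have been studied by simulation~\cite{CRZ}, but we know of no theorem that identifies them.

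In this paper we identify them, for $\beta_c<\beta\le1/(4\sqrt r)$ and all fields below the spinodal field. Throughout the crossover, the frequency of every local spin pattern follows a deterministic curve, which is the same for all locally tree-like graphs with good spectral expansion. The critical droplet looks locally like the unstable Gibbs state on the tree. The system stays near this state for a time of order $\log n$, with Gumbel fluctuations. Such a law is known for one-dimensional diffusions~\cite{CGLM,Bak2}; see~\cite{Bak1} for a related exit problem in the Curie--Weiss model. The precise statements are Theorems~\ref{thm-tree} and~\ref{thm-main}.

The main difficulty is uniqueness. Reversibility suggests that the way up is a way down run backwards, but an unstable state of an infinite system could have many ways down. We remove the top eigenvalue from the interaction and regard it as a time-dependent field. The remaining system forgets its past exponentially fast, so the magnetization solves a closed equation with memory. By reversibility, the linearization of this equation has a completely monotone kernel, and this leaves exactly one unstable direction.

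Splitting off a low rank part of the interaction is a known device for proving functional inequalities; see~\cite{KLR,BBD}, which build on~\cite{BB,EKZ}. Our gradient estimate is a Bakry--\'Emery computation~\cite{BE}, and an integrated relative of it appears in~\cite{Wang}. We count transitions in the stationary process, as in transition path theory~\cite{EV}.

\section{Model definitions and preliminary results}\label{sec-defs}

We first describe the graphs, the dynamics and their limits on the tree. We then give three conditions that together determine the crossover.

\subsection{Random regular graphs}

Let $G_n=([n],E_n)$ be a simple $r$-regular graph with adjacency matrix $A$.

\begin{definition}[Tree-like expanders]
The graphs $G_n$ are \emph{tree-like expanders} if, for every $k$, they have $o(n)$ cycles of length $k$, and all eigenvalues of $A$ except the largest have absolute value at most $2\sqrt r$.
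\end{definition}

A uniformly random $r$-regular graph has a bounded expected number of cycles of each length. By Friedman's theorem~\cite{Fri}, its nontrivial eigenvalues have absolute value at most $2\sqrt{r-1}+o(1)$ with high probability. Every limit that we prove for tree-like expanders therefore holds for random regular graphs, in probability with respect to the graph.

\subsection{Ising model and dynamics}

For $\sigma\in\{-1,+1\}^n$ let
\[
H(\sigma)=-\sum_{(i,j)\in E_n}\sigma_i\sigma_j-h\sum_i\sigma_i,\qquad
\mu_n(\sigma)\propto e^{-\beta H(\sigma)},\qquad m(\sigma)=\frac1n\sum_i\sigma_i .
\]
We write $\boxminus$ for the all minus configuration. Let $\partial_if$ be half the difference between the values of $f$ at $\sigma_i=+1$ and at $\sigma_i=-1$. The \emph{Glauber dynamics} $(X_t)$ resamples each spin at rate one from its conditional law. Its generator is
\begin{equation}\label{eq-gen}
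\cL f=\sum_i\Big(\tanh\Big(\beta\sum_{j\sim i}\sigma_j+\beta h\Big)-\sigma_i\Big)\partial_if .
\end{equation}
It is reversible for $\mu_n$, and monotone in the initial state and in $h$. Its law is $\prob_\sigma$ when started from $\sigma$, and $\prob_\pi$ when started from a distribution $\pi$. Throughout, $K=\beta r$ and $\theta=\tanh\beta$.

\subsection{Local statistics and the tree}

Let $\mathbb T$ be the $r$-regular tree with root $o$. Fix a metric $d$ for weak convergence of laws on $\{-1,+1\}^{\mathbb T}$, and put $m(\nu)=\nu(\sigma_o)$. The \emph{local statistics} $L(\sigma)$ of a configuration on $G_n$ are the law of its pullback under a uniformly random covering map $\mathbb T\to G_n$. Thus $L(\sigma)$ records the frequencies of all local patterns. For a local function $f$ on the tree we write $\bar f(\sigma)=L(\sigma)(f)$. Then $|\partial_i\bar f|=O(1/n)$.

Formula~\eqref{eq-gen} also defines a monotone Feller semigroup $(S_t)$ on the tree~\cite{Lig}. An \emph{orbit} is a family of laws $(\nu_t)_{t\in\mathbb R}$ with $\nu_sS_t=\nu_{s+t}$ for $t\ge0$. The following approximation is standard; compare~\cite{LRW}.

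\begin{lemma}[Bounded times]\label{lem-local}
For all $T,\eps>0$ there is $c>0$ such that, for large $n$ and all $\sigma$,
\[
\prob_\sigma\Big[\sup_{t\le T}d(L(X_t),L(\sigma)S_t)>\eps\Big]\le e^{-cn}.
\]
\end{lemma}
\begin{proof}
Information travels along chains of updates. The expected number of chains of length $k$ from a given vertex within time $t$ is at most $(rt)^k/k!$. Hence, for local $f$, we have $\expec_\sigma\bar f(X_t)=L(\sigma)S_t(f)+o(1)$ uniformly in $\sigma$, and flipping one spin changes this expectation by $O(1/n)$. The martingale $s\mapsto\expec[\bar f(X_t)\mid X_s]$ thus makes jumps of size $O(1/n)$ at rate at most $n$. Apply Freedman's inequality~\cite{Fre} on a fine grid of times, and a Poisson bound to the number of updates between grid points.
\end{proof}

Applying the lemma at integer times gives a sequence $\eps_n\to0$ such that, with probability $1-o(1)$ uniformly in the initial state,
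\[
d(L(X_{s+t}),L(X_s)S_t)\le\eps_n\qquad\text{for all }s\le n^3,\ t\le1/\eps_n .
\]
We call such paths \emph{regular}. For a sequence of regular paths and times $t_n\to\infty$ with $t_n\le3n^2$, the functions $t\mapsto L(X_{t_n+t})$ have locally uniform subsequential limits, and each limit is an orbit.

We next recall the equilibrium theory on the tree. Let $F(b)=\artanh(\theta\tanh b)$, so that $0<F'\le\theta$.

\begin{proposition}[{Extremal Gibbs measures~\cite[Chapter 12]{Geo}}]\label{prop-georgii}
Every extremal Gibbs measure on $\mathbb T$ with field $h'$ is a tree-indexed Markov chain with edge marginals proportional to $\exp(\beta\sigma_i\sigma_j+b_{i\to j}\sigma_i+b_{j\to i}\sigma_j)$, where
\[
b_{i\to j}=\beta h'+\sum_{k\sim i,\,k\ne j}F(b_{k\to i}).
\]
Conversely, every solution of these equations defines a Gibbs measure.
\end{proposition}

For $b\in\mathbb R$, let $\nu^b$ be the chain with all $b_{i\to j}=b$. Its field and its magnetization are
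\[
\hat h(b)=\beta^{-1}\big(b-(r-1)F(b)\big),\qquad \hat m(b)=\tanh(b+F(b)).
\]
Suppose that $\beta>\beta_c=\artanh\frac1{r-1}$. Since $F'$ is strictly decreasing in $|b|$, the odd function $\hat h$ increases, then decreases, then increases. Its value at the local maximum is the \emph{spinodal field} $h_c(\beta)>0$. For $|h|<h_c(\beta)$, the equation $\hat h(b)=h$ has three solutions $b^-<b^0<b^+$, with $\hat h'(b^\pm)>0>\hat h'(b^0)$. We denote the corresponding measures by $\nu^-,\nu^0,\nu^+$ and their magnetizations by $m^-<m^0<m^+$.

\subsection{The crossover}

Fix levels $m^-<m_1<m^0<m_2<m^+$, and define
\[
\tau=\inf\{t\ge0:m(X_t)\ge m_2\},\qquad \tau'=\sup\{t<\tau:m(X_t)\le m_1\}.
\]
We call $\tau$ the \emph{metastable time} and $D=\tau-\tau'$ the \emph{duration} of the crossover.

We will study the crossover from its middle. For a sequence $u_n\to m^0$, define the probability measure $\pi$ and the multiple $\mu^*$ of $\mu_n$ by
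\begin{equation}\label{eq-pi}
\pi\propto\mu_n\,e^{-Kn(m-u_n)^2/2},\qquad \mu^*=\pi\,e^{Kn(m-u_n)^2/2}.
\end{equation}
Suppose that $\nu^\uparrow$ and $\nu^\downarrow$ are orbits from $\nu^0$ to $\nu^+$ and from $\nu^0$ to $\nu^-$, with strictly monotone magnetizations, $m(\nu^\uparrow_0)=m_2$ and $m(\nu^\downarrow_0)=m_1$. Let $\lambda_n\to\lambda>0$, and let $c_\uparrow,c_\downarrow,v,\Delta>0$. Finally, let $Z_n$ be a real function of the path $(X_t)_{t\ge0}$, which will measure the push that the path receives away from $\nu^0$. We use the following conditions.

\begin{description}
\item[Condition (1)]
Run two conditionally independent copies from the same $X_0\sim\pi$. Then $(\sqrt n(m(X_0)-u_n),Z_n,Z_n')$ converges in law to $(Y,Z,Z')$, where $Y$ has no atoms and, for some $c>0$,
\[
\expec\big[e^{KY^2/2};Z\in dz,\,Z'\in dz'\big]=c\,e^{zz'/v}\,dz\,dz'.
\]
Moreover, $\sqrt n\int_0^T|m(X_t)-u_n|\,dt$ is tight for each $T$.

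\item[Condition (2)]
Let $\star$ be $\uparrow$ if $Z_n>0$ and $\downarrow$ otherwise, and let $T_n=\lambda_n^{-1}\log(c_\star\sqrt n/|Z_n|)$. For each $T$, in $\prob_\pi$-probability,
\[
\sup_{0\le t\le T_n+T}d\big(L(X_t),\nu^\star_{t-T_n}\big)\to0 .
\]

\item[Condition (3)]
For each small $\delta>0$, put $W=\{\sigma:d(L(\sigma),\nu^-)\le\delta\}$. There are probability measures $\tilde\mu$ with $\tilde\mu(W)\to1$ and $\tilde\mu=e^{-\Delta n+o(n)}\mu^*$ uniformly on $W$, such that
\[
\prob_\sigma[\tau\le3n^2]\to0,\qquad\|\prob_\sigma[X_t\in\cdot\,]-\tilde\mu\|_{\rm TV}\to0,
\]
uniformly in $\sigma\in W\cup\{\boxminus\}$ and $t\in[n^2,3n^2]$.
\end{description}

\begin{proposition}[From the conditions to the crossover]\label{prop-reduction}
If Conditions {\bf (1)}--{\bf (3)} hold, then so do the three conclusions of Theorem~\ref{thm-main} below, with $t_n=\lambda_n^{-1}\log(c_\uparrow c_\downarrow n/v)$.
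\end{proposition}

The proof is in Appendix~\ref{apx}.

\section{Main results and discussion}

From now on we assume that
\begin{equation}\label{eq-range}
\beta_c<\beta\le\frac1{4\sqrt r}\qquad\text{and}\qquad|h|<h_c(\beta).
\end{equation}
This range is nonempty exactly when $r\ge18$. Our first result constructs the limiting curve on the tree.

\begin{theorem}[The two ways down]\label{thm-tree}
For $b>b^0$ close to $b^0$, let $t(b)$ be the first time at which $\nu^bS_t$ has magnetization $m_2$. For $b<b^0$ close to $b^0$, use $m_1$ instead.
\begin{enumerate}[(i)]
\item The limits
\[
\nu^\uparrow_t=\lim_{b\downarrow b^0}\nu^bS_{t(b)+t},\qquad \nu^\downarrow_t=\lim_{b\uparrow b^0}\nu^bS_{t(b)+t}
\]
exist for all $t\in\mathbb R$. They are orbits from $\nu^0$ to $\nu^+$ and from $\nu^0$ to $\nu^-$. Both are stochastically monotone, with strictly monotone magnetization.
\item There is $\lambda=\lambda(r,\beta,h)>0$ such that, for both orbits, $e^{-\lambda t}(m(\nu_t)-m^0)$ has a finite nonzero limit as $t\to-\infty$.
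\item Each orbit meets the family $\{\nu^b:b\in\mathbb R\}$ at most at a discrete set of times.
\end{enumerate}
\end{theorem}

The main result says that the crossover follows this curve.

\begin{theorem}[Tube of typical trajectories]\label{thm-main}
Let $G_n$ be tree-like expanders, for example random $r$-regular graphs. Assume~\eqref{eq-range} and start the dynamics from $\boxminus$. As $n\to\infty$, the following hold.
\begin{enumerate}[(i)]
\item For every $T>0$, in probability,
\[
\sup_{-D/2\le t\le T}\Big(d\big(L(X_{\tau'-t}),\nu^\downarrow_t\big)+d\big(L(X_{\tau+t}),\nu^\uparrow_t\big)\Big)\to0 .
\]
\item There are numbers $t_n=(1+o(1))\lambda^{-1}\log n$, depending on $G_n$, such that
\[
\prob_\boxminus[\lambda(D-t_n)\le x]\to\exp(-e^{-x})\qquad\text{for all }x\in\mathbb R.
\]
\item In probability,
\[
\frac1n\log\tau\to\Delta=\beta\int_{b^-}^{b^0}(\hat h(b)-h)\,\hat m'(b)\,db .
\]
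\end{enumerate}
\end{theorem}

Part (i) also identifies the critical droplet. Except for a bounded time at either end, the configuration during the crossover is locally close to $\nu^0$. In the middle of the crossover, the set of plus spins has
\[
\frac{1+m^0}{2}\,n+o(n)\ \text{ vertices and }\ \frac{rn/2}{1+e^{2\beta}\cosh 2b^0}+o(n)\ \text{ boundary edges}.
\]

Classical nucleation theory pictures a droplet that is in equilibrium, given its size, at each stage of its growth. By~\cite{GPY}, these equilibria are the measures $\nu^b$. Our results show that this picture gives the correct critical droplet but, by Theorem~\ref{thm-tree}(iii), the wrong route to it. The constant $\Delta$ is the Bethe free energy barrier suggested by~\cite{CHK,GPY,CRZ}. Part (iii) of Theorem~\ref{thm-main} is a by-product, included so that all three questions are answered in the same setting.

We do not cover all subcritical temperatures, and in particular not the zero temperature limit of~\cite{Dom}. The bound on $\beta$ in~\eqref{eq-range} is about a quarter of the reconstruction threshold $\artanh(1/\sqrt{r-1})$. We expect both theorems to hold up to that threshold for all $r\ge3$. Beyond it, at $h=0$, the critical droplet is expected to be a spin glass state, so the statement itself should change. We also use heat-bath rates rather than the Metropolis rates of~\cite{Dom}, because the proof needs rates that are smooth in the local field.

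\section{Proofs}

Sections~\ref{sec-driven}--\ref{sec-unstable} prove Theorem~\ref{thm-tree}, and the remaining subsections verify Conditions {\bf (1)}--{\bf (3)}. It is enough to verify them along a further subsequence of any given subsequence. Indeed, the orbits, $\lambda$ and $\Delta$ do not depend on the subsequence, and $t_n$ can be taken to be the $e^{-1}$-quantile of $D$.

We may therefore assume that the sets $\{L(\sigma):\sigma\in\{-1,+1\}^n\}$ converge in the Hausdorff metric to a compact set $\cK$. By Lemma~\ref{lem-local}, $\cK$ is invariant under $S_t$. Below, $n$ is large, and $C,c>0$ and $\alpha\in(0,1)$ are constants that do not depend on $n$.

\subsection{The driven dynamics}\label{sec-driven}

Let $J_{ij}=\beta A_{ij}-K/n$ for $i\ne j$, and $J_{ii}=0$. By~\eqref{eq-range},
\begin{equation}\label{eq-J}
\|J\|\le\tfrac12+\tfrac Kn,\qquad\sum_jJ_{ij}^2\le\tfrac1{16},\qquad|J_{ij}|\le\beta<0.06,\qquad\sum_j|J_{ij}|\le2K.
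\end{equation}
For $a\in\mathbb R$ put
\[
\phi_j=\tanh\big((J\sigma)_j+Ka+\beta h\big),\qquad\cL_af=\sum_j(\phi_j-\sigma_j)\partial_jf .
\]
This generator is reversible for $\pi_a\propto\mu_ne^{-Kn(m-a)^2/2}$. Its Dirichlet form and carr\'e du champ are
\[
\cE_a(f,g)=\sum_j\pi_a\big((1-\phi_j^2)\partial_jf\,\partial_jg\big),\qquad
\Gamma_a(f)=2\sum_j(1-\sigma_j\phi_j)(\partial_jf)^2 .
\]
The true generator $\cL$ is recovered by taking $a=m(\sigma)-\sigma_j/n$ in $\phi_j$.

A \emph{drive} is a bounded continuous function $u(t)$. Let $P^u_{s,t}$ be the transition operators of the process with generator $\cL_{u(t)}$ at time $t$. With $\nabla f=(\partial_if)_i$ and the Euclidean norm, define
\[
[f]=\sqrt n\,\max_\sigma|\nabla f(\sigma)| .
\]
Then $[m]=1$, and $[\bar f]=O(1)$ for local $f$. The gradient of the multilinear extension of $f$ to $[-1,1]^n$ is an average of values of $\nabla f$, so $\max f-\min f\le2[f]$.

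\begin{lemma}[Fading memory]\label{lem-grad}
For every drive, $[P^u_{s,t}f]\le e^{-(t-s)/4}[f]$.
\end{lemma}
\begin{proof}
Write $f_i=\partial_if$ and $f_{ij}=\partial_i\partial_jf$. The rule $\partial_i(fg)=f_ig+fg_i-2\sigma_if_ig_i$ gives
\[
\partial_i\cL_af=\cL_af_i-f_i+\sum_j(\partial_i\phi_j)(f_j-2\sigma_if_{ij}).
\]
Completing the square in $f_{ij}$, we obtain
\begin{align*}
&\tfrac12\cL_a|\nabla f|^2-\nabla f\cdot\nabla\cL_af\\
&\qquad=|\nabla f|^2+\sum_{i,j}\Big((1-\sigma_j\phi_j)f_{ij}^2+2\sigma_if_i(\partial_i\phi_j)f_{ij}-f_i(\partial_i\phi_j)f_j\Big)\\
&\qquad\ge|\nabla f|^2-\sum_{i,j}f_i(\partial_i\phi_j)f_j-\sum_{i,j}f_i^2\frac{(\partial_i\phi_j)^2}{1-\sigma_j\phi_j}.
\end{align*}
By Taylor's formula, $|\partial_i\phi_j-(1-\phi_j^2)J_{ij}|\le J_{ij}^2$. So the matrix $(\partial_i\phi_j)$ has norm at most $\|J\|+1/16$. Since $\log\tanh'$ is $2$-Lipschitz, we also have $|\partial_i\phi_j|\le|J_{ij}|\min\{1,e^{4\beta}(1-\phi_j^2)\}$. The last fraction is therefore at most $2e^{4\beta}J_{ij}^2\le2.6J_{ij}^2$. By~\eqref{eq-J}, the right-hand side is at least
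\[
\big(\tfrac12-\tfrac{3.6}{16}-\tfrac Kn\big)|\nabla f|^2\ge\tfrac14|\nabla f|^2 .
\]
Differentiating $q\mapsto P^u_{s,q}|\nabla P^u_{q,t}f|^2$ now yields $|\nabla P^u_{s,t}f|^2\le e^{-(t-s)/2}P^u_{s,t}|\nabla f|^2$.
\end{proof}

It follows that $P^u_{s,t}f$ converges, as $s\to-\infty$, to a constant $E^u_tf$. For a constant drive $a$ this constant is $\pi_a(f)$. Applied to eigenfunctions, the lemma shows that $\cL_a$ has spectral gap at least $1/4$. Hence
\begin{equation}\label{eq-poincare}
\Var_{\pi_a}f\le4\cE_a(f,f)\le4[f]^2/n .
\end{equation}

We also need cruder bounds in stronger norms. Let
\[
[f]_1=n\max_i\|\partial_if\|_\infty\ge[f],\qquad[f]_2=n\max_i\sum_j\|\partial_i\partial_jf\|_\infty .
\]

\begin{lemma}\label{lem-smooth}
The operator $P^u_{s,t}$ increases each of $[f]_1$ and $[f]_1+[f]_2$ by a factor of at most $e^{C(t-s)}$.
\end{lemma}
\begin{proof}
We use the product rule in the form $\partial_i(fg)=\langle f\rangle g_i+f_i\langle g\rangle$, where brackets denote averaging over the spins that have been differentiated. For $i\ne k$ it gives
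\begin{align*}
\partial_i\cL_af&=\sum_{j\ne i}(\langle\phi_j\rangle-\sigma_j)\partial_jf_i-f_i+\sum_j(\partial_i\phi_j)\langle f_j\rangle,\\
\partial_k\partial_i\cL_af&=\sum_{j\ne i,k}(\langle\phi_j\rangle-\sigma_j)\partial_jf_{ik}-2f_{ik}\\
&\qquad+\sum_j\Big(\langle\partial_k\phi_j\rangle\langle f_{ij}\rangle+\langle\partial_i\phi_j\rangle\langle f_{jk}\rangle+(\partial_i\partial_k\phi_j)\langle f_j\rangle\Big).
\end{align*}
In each line the first sum is a Markov generator. Let $\delta_i$ and $\delta_{ik}$ be the supremum norms of the first and second derivatives of $P^u_{s,t}f$, as functions of $t-s$ with $t$ fixed. The maximum principle gives, in integrated form,
\[
\dot\delta_i\le\sum_j|J_{ij}|\delta_j,\qquad
\dot\delta_{ik}\le\sum_j\big(|J_{kj}|\delta_{ij}+|J_{ij}|\delta_{jk}+|J_{ij}J_{jk}|\delta_j\big).
\]
Sum the second inequality over $k$, and use~\eqref{eq-J} and Gronwall's lemma.
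\end{proof}

Let $B_af=\frac{d}{da}\cL_af=K\sum_j(1-\phi_j^2)\partial_jf$. Directly from the definitions,
\begin{equation}\label{eq-B}
|B_af|\le K[f],\qquad\Big|\frac{d}{da}B_af\Big|\le K^2[f],\qquad[B_af]_1\le C([f]_1+[f]_2).
\end{equation}
Put $M_n(a)=\pi_a(m)$ and $P^a_t=e^{t\cL_a}$. Let $\rho_{n,a}$ be $Kn$ times the spectral measure of $-\cL_a$ at $m-M_n(a)$. Since $\pi_a(B_af)=Kn\,\cE_a(m,f)$, the \emph{response kernel}
\begin{equation}\label{eq-k}
k_{n,a}(t)=\pi_a(B_aP^a_tm)=\int_{[1/4,\infty)}\omega e^{-\omega t}\rho_{n,a}(d\omega)
\end{equation}
satisfies $0\le k_{n,a}(t)\le Ke^{-t/4}$. Its integral is $Kn\Var_{\pi_a}m=M_n'(a)$.

For a function of time we write $\|y\|_t=\sup_{s\le t}|y(s)|$ and $k*y(t)=\int_0^\infty k(s)y(t-s)\,ds$.

\begin{lemma}[Linear response]\label{lem-response}
If two drives satisfy $\|u-a\|_t\le\eta$ and $\|\tilde u-a\|_t\le\eta$, then
\[
\big|E^u_tm-E^{\tilde u}_tm-k_{n,a}*(u-\tilde u)(t)\big|\le C\eta^\alpha\|u-\tilde u\|_t .
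\]
\end{lemma}
\begin{proof}
Duhamel's formula reads
\begin{equation}\label{eq-duhamel}
E^u_tf-E^{\tilde u}_tf=\int_{-\infty}^tE^{\tilde u}_s\big[(\cL_{u(s)}-\cL_{\tilde u(s)})P^u_{s,t}f\big]\,ds .
\end{equation}
In particular, this difference is at most $4K[f]\|u-\tilde u\|_t$ in absolute value. We claim that, for $|a'-a|\le\eta$,
\[
\big|E^{\tilde u}_s[B_{a'}P^u_{s,t}m]-k_{n,a}(t-s)\big|\le C\min\{e^{-(t-s)/4},\eta e^{C(t-s)}\}.
\]
The first bound follows from Lemma~\ref{lem-grad} and~\eqref{eq-B}. For the second, we make three replacements. Replacing $a'$ by $a$ costs $K^2\eta$. By Duhamel's formula, Lemma~\ref{lem-smooth} and~\eqref{eq-B}, we have $[P^u_{s,t}m-P^a_{t-s}m]_1\le C\eta e^{C(t-s)}$, so we can replace $P^u$ by $P^a$. Finally, replacing $E^{\tilde u}_s$ by $\pi_a$ costs at most $4K\eta[B_aP^a_{t-s}m]\le C\eta e^{C(t-s)}$.

The integral of the minimum over $s\le t$ is at most $C\eta^\alpha$. Inserting this in~\eqref{eq-duhamel} with $f=m$ proves the lemma.
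\end{proof}

Taking constant drives shows that the functions $M_n'$ are uniformly H\"older continuous.

\subsection{Equilibria of the driven dynamics}

Let $U(b)=\hat m(b)+(\hat h(b)-h)/r$. With $x=\tanh b$ we have
\begin{align*}
\hat m'(b)&=\frac{(1+\theta)(1-\theta x^2)(1-x^2)}{(1+\theta x^2)^2}\ge(1-2\theta)(1-x^2),\\
F'(b)&=\frac{\theta(1-x^2)}{1-\theta^2x^2}\le\theta(1+2\theta)(1-x^2).
\end{align*}
Therefore $KU'=K\hat m'+1-(r-1)F'\ge1-4r\theta^2\ge3/4$, and $U$ is a diffeomorphism of $\mathbb R$.

\begin{lemma}\label{lem-static}
Under $\pi_a$, the local statistics converge in probability to $\nu^b$, where $U(b)=a$. In particular, $\nu^b\in\cK$ for all $b$.
\end{lemma}
\begin{proof}
By~\eqref{eq-poincare}, it is enough to identify a deterministic subsequential limit $\nu$. It is invariant under the automorphisms of $\mathbb T$. Since $(J\sigma)_i=\beta(A\sigma)_i-Km(\sigma)+O(1/n)$, the single-site conditional laws show that $\nu$ is a Gibbs measure with field $h'=h+r(a-m(\nu))$.

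Let $g_o$ be a local function that is invariant under automorphisms fixing $o$, and let $g_k$ be its translates. It induces a function on the vertices of $G_n$. Applying the eigenvalue bound to that function and passing to the limit gives
\begin{equation}\label{eq-expander}
\Var_\nu\Big(\sum_{k\sim o}g_k\Big)\le4r\Var_\nu(g_o).
\end{equation}
By conditioning on large balls, this extends to all $g_o\in L^2(\nu)$ with the same invariance.

Decompose $\nu$ into extremal Gibbs measures. The numbers $b_{i\to j}$ of Proposition~\ref{prop-georgii} then become bounded tail measurable functions. Let
\[
g_i=\beta h'+\sum_{k\sim i}F(b_{k\to i}),
\]
so that $\tanh g_i$ is the conditional mean of $\sigma_i$ given the tail. The number $x=F(b_{k\to i})$ solves $x=F(g_k-F(g_i-x))$. Hence $x=\psi(g_k,g_i)$ for a fixed function $\psi$, whose Lipschitz constants in its two arguments are at most $\theta/(1-\theta^2)$ and $\theta^2/(1-\theta^2)$. In the identity $g_o=\beta h'+\sum_k\psi(g_k,g_o)$, replace the second argument by $\nu(g_o)$ and apply~\eqref{eq-expander}. This gives
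\[
\sqrt{\Var_\nu g_o}\le\frac{2\sqrt r\,\theta+r\theta^2}{1-\theta^2}\sqrt{\Var_\nu g_o}.
\]
The factor is less than one by~\eqref{eq-range}. So $g_o$ is constant, and all $b_{i\to j}$ equal one constant $b$. Thus $\nu=\nu^b$ with $\hat h(b)=h'$, which is the equation $U(b)=a$.
\end{proof}

As the $M_n'$ are equicontinuous, $M_n$ converges to $M=\hat m\circ U^{-1}$ locally in $C^1$. The fixed points of $M$ are $m^-,m^0,m^+$. From $M'\circ U=\hat m'/(\hat m'+\hat h'/r)$ we get
\begin{equation}\label{eq-slopes}
M'(m^-)<1<M'(m^0).
\end{equation}

\begin{lemma}[The closed equation]\label{lem-closed}
Let $(\nu_t)$ be an orbit in $\cK$, and let $u(t)=m(\nu_t)$. Then $\nu_t(f)=\lim_nE^u_t\bar f$ for every local $f$. In particular, the orbit is determined by its magnetization, and the only stationary laws in $\cK$ are $\nu^-,\nu^0,\nu^+$.
\end{lemma}
\begin{proof}
Fix $T$ and choose $\sigma^{(n)}$ with $L(\sigma^{(n)})\to\nu_{t-T}$. At time $t-T$, start the true dynamics $X$ and the dynamics driven by $u$ from $\sigma^{(n)}$, with the same clocks and the same uniform variables. The expected fraction $q(s)$ of vertices at which they disagree satisfies
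\[
\dot q(s)\le Cq(s)+C\,\expec|m(X_s)-u(s)|+C/n .
\]
By Lemma~\ref{lem-local}, $q(t)\to0$, and so $P^u_{t-T,t}\bar f(\sigma^{(n)})\to\nu_t(f)$. The left-hand side is within $2[\bar f]e^{-T/4}$ of $E^u_t\bar f$. Now let $T\to\infty$. For a constant orbit, Lemma~\ref{lem-static} gives $\nu_t=\nu^b$ with $U(b)=\hat m(b)$, that is, $\hat h(b)=h$.
\end{proof}

\subsection{The unstable direction: proof of Theorem~\ref{thm-tree}}\label{sec-unstable}

By~\eqref{eq-slopes}, there are $u_n\to m^0$ with $M_n(u_n)=u_n$. This is our choice in~\eqref{eq-pi}, so that $\pi=\pi_{u_n}$. We write $P_t,B,\cE,\Gamma,k_n,\rho_n$ for the objects at $a=u_n$.

By~\eqref{eq-poincare}, $\int\omega^2d\rho_n=Kn\Var_\pi(\cL_{u_n}m)$ is bounded. Passing to a subsequence, we may assume that $\rho_n\to\rho$ weakly and with first moments. Then $k_n\to k$ pointwise, where $k$ is given by~\eqref{eq-k} with $\rho$. The mass of $\rho$ is $M'(m^0)>1$. We can therefore define $\lambda>0$ and $w$ by
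\begin{equation}\label{eq-lambda}
\int\frac{\omega}{\omega+\lambda}\,\rho(d\omega)=1,\qquad w(t)=\int\frac{\omega}{\omega+\lambda}e^{-\omega t}\rho(d\omega).
\end{equation}
Define $\lambda_n\to\lambda$ and $w_n\to w$ in the same way from $\rho_n$. The next lemma shows that a single number carries the instability.

\begin{lemma}[The unstable coordinate]\label{lem-volterra}
Let $y$ be bounded, and put $g=y-k*y$ and $z=w*y$. Then $z$ is Lipschitz with derivative $\dot z=\lambda z+g$, and
\begin{equation}\label{eq-recover}
y=\kappa z+\dot z+j*\dot z,
\end{equation}
where $0<\kappa\le K$ and $|j(t)|\le Ke^{-t/4}$. In particular, $\|y\|_t\le C(\|z\|_t+\|g\|_t)$. The same holds for $k_n,w_n,\lambda_n$.
\end{lemma}
\begin{proof}
By~\eqref{eq-lambda}, $w(0)=1$, and $p=-w'=k-\lambda w$ is a probability density. Hence $\dot z=y-p*y=\lambda z+g$.

The hazard rate $p/w$ is an average of $\omega$, so it is at least $1/4$. It is nonincreasing because $w$ is log-convex, so it is at most $p(0)\le K$. Consider the renewal process with density $p$. Its renewal density $R=\sum_{\ell\ge1}p^{*\ell}$ at time $t$ is the expected hazard rate at that time. Couple the process with its stationary version by letting a common Poisson clock of rate $1/4$ force renewals. This gives $|R(t)-\kappa|\le Ke^{-t/4}$, where $\kappa=1/\int w\le K$.

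Put $j=R-\kappa$, and let $\delta_0$ be the unit mass at zero. We have $(\delta_0+R)*(\delta_0-p)=\delta_0$ and $1*(\delta_0-p)=w$. Therefore $\kappa w+(\delta_0+j)*(\delta_0-p)=\delta_0$. Convolving with $y$ gives~\eqref{eq-recover}.
\end{proof}

\begin{proposition}[Uniqueness]\label{prop-unique}
Let $(\nu_t)$ be an orbit in $\cK$ such that $y(t)=m(\nu_t)-m^0\to0$ as $t\to-\infty$. Then $e^{-\lambda t}\,w*y(t)$ has a finite limit as $t\to-\infty$, which we call the \emph{amplitude} of the orbit. Two such orbits with the same amplitude are equal.
\end{proposition}
\begin{proof}
Take two orbits in $\cK$ whose magnetizations stay within $\eta$ of $m^0$ up to time $t$. Let $y$ now be the difference of their magnetizations, and define $g$ and $z$ as in Lemma~\ref{lem-volterra}. Lemmas~\ref{lem-response} and~\ref{lem-closed} give $\|g\|_t\le C\eta^\alpha\|y\|_t$. For small $\eta$, Lemma~\ref{lem-volterra} then gives $\|y\|_t\le C\|z\|_t$. For $s\le t$,
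\[
z(s)=e^{-\lambda(t-s)}z(t)-\int_s^te^{-\lambda(q-s)}g(q)\,dq ,
\]
so that $\|z\|_t\le|z(t)|+C\eta^\alpha\|z\|_t$. For small $\eta$ we conclude that
\begin{equation}\label{eq-cone}
\|y\|_t\le C|z(t)|,\qquad|\dot z(t)-\lambda z(t)|\le C\eta^\alpha|z(t)| .
\end{equation}

First let the second orbit be the constant orbit $\nu^0$. If $z$ vanishes at some sufficiently early time, then the first orbit is constant too, by~\eqref{eq-cone} and Lemma~\ref{lem-closed}. Otherwise $z$ has a fixed sign at early times, and decays exponentially as $t\to-\infty$. Taking $\eta=\|y\|_t$ in~\eqref{eq-cone} gives $|\dot z/z-\lambda|\le C|z|^\alpha$, which is integrable at $-\infty$. So the amplitude exists, and it vanishes only for the constant orbit.

Now take two orbits with the same nonzero amplitude. Their functions $z$ both take all small values of one sign at early times. After shifting one orbit, we can make these functions agree at an early time $t$. By~\eqref{eq-cone} the two magnetizations then agree up to time $t$, and by Lemma~\ref{lem-closed} the orbits agree. Since the amplitudes were equal, the shift is zero.
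\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tree}]
We use the set $\cK$ of any sequence of tree-like expanders. The construction in (i) is the usual one for connecting orbits of monotone systems~\cite{DH}.

(i) For $b\in(b^0,b^+)$, the law $\nu^b$ is stationary for the field $\hat h(b)<h$. By monotonicity, $\nu^bS_t$ dominates $\nu^b$, and so it increases stochastically with $t$. Its limit is a stationary law in $\cK$ with magnetization above $m^0$, and is therefore $\nu^+$. Thus $t(b)$ is finite. By continuity, $t(b)\to\infty$ as $b\downarrow b^0$.

Any subsequential limit of $\nu^bS_{t(b)+t}$ is an increasing orbit in $\cK$. Its magnetization is at least $m^0$, and equals $m_2$ at time zero. Its limits at $\mp\infty$ are stationary, so they are $\nu^0$ and $\nu^+$. For a local function $f$ on the tree, $\|\cL^\ell f\|_\infty\le C^\ell\ell!$. Hence the magnetization is analytic in time, and so it is strictly increasing. All these limit orbits have positive amplitude, so by Proposition~\ref{prop-unique} they are time shifts of one another. The normalization at time zero makes them equal. The argument for $\nu^\downarrow$ is symmetric.

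(ii) By~\eqref{eq-cone} and~\eqref{eq-recover}, $e^{-\lambda t}y(t)$ converges as $t\to-\infty$. The limit is nonzero because the amplitude is. This also shows that $\lambda$ does not depend on the graphs or on the subsequence.

(iii) Suppose that such times accumulate at $t$. Then $\nu_t=\nu^b$ for some $b$, and $\frac{d}{dt}\nu_t$ is a multiple of $\frac{d}{db}\nu^b$. Since $\nu_t$ is not stationary, $\gamma=\beta(h-\hat h(b))\ne0$. Put $x_j=\beta\sum_{i\sim j}\sigma_i+\beta\hat h(b)$. Because $\nu^b$ is a Gibbs measure for the field $\hat h(b)$,
\[
\frac{d}{dt}\nu_t(f)=\sum_j\nu^b\big(f\,\chi(x_j)(\sigma_j-\tanh x_j)\big),
\]
where
\[
\chi(x)=\frac{\tanh(x+\gamma)-\tanh x}{1-\tanh^2x}=\sinh\gamma\,\big(\cosh\gamma-\sinh\gamma\,\tanh(x+\gamma)\big).
\]
Consider the conditional log-odds of $\sigma_o$ given its neighbours. By the Markov property of $\nu^b$, the term of a neighbour $j$, conditioned on $\sigma_o$ and all neighbours of $o$, depends only on $(\sigma_o,\sigma_j)$. More distant terms contribute nothing. So the time derivative of the log-odds is $2\chi(x_o)$ plus an affine function of $x_o$. Along the family $\nu^b$, the derivative of the log-odds is constant. Hence $\chi$ is affine on the $r+1\ge4$ values of $x_o$. This is impossible, as a line meets the graph of $\tanh$ at most three times.
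\end{proof}

We let $c_\uparrow$ and $-c_\downarrow$ be the amplitudes of $\nu^\uparrow$ and $\nu^\downarrow$.

\subsection{Condition (1): the initial push}

Start the true dynamics from $X_0\sim\pi$. Put $y(t)=m(X_t)-u_n$ for $t\ge0$, and $y(t)=0$ for $t<0$. Define $\xi_f$ by
\begin{equation}\label{eq-dynkin}
f(X_t)-\pi(f)=\int_0^t(\cL-\cL_{u_n})P_{t-s}f(X_s)\,ds+\xi_f(t).
\end{equation}
In this subsection only, extend the path to negative times by the stationary dynamics with generator $\cL_{u_n}$. By Dynkin's formula, $\xi_f(t)$ is the terminal value of the martingale part of $s\mapsto P_{t-s}f(X_s)$ on $(-\infty,t]$. By Lemma~\ref{lem-grad}, this martingale has jumps at most $2[f]/\sqrt n$ and predictable variation at most $8[f]^2/n$. Freedman's inequality gives
\begin{equation}\label{eq-noise}
\prob_\pi\big[|\xi_f(t)|>x[f]/\sqrt n\big]\le Ce^{-cx}.
\end{equation}
By~\eqref{eq-B}, for any function $g$,
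\begin{equation}\label{eq-feedback}
(\cL-\cL_{u_n})g=(m-u_n)Bg+O\big(((m-u_n)^2+1/n)[g]\big).
\end{equation}
It follows that
\begin{equation}\label{eq-obs}
|f(X_t)-\pi(f)|\le C[f]\int_0^te^{-(t-s)/4}\big(|y(s)|+1/n\big)\,ds+|\xi_f(t)| .
\end{equation}
With $f=m$, Gronwall's lemma gives $\expec_\pi|y(t)|\le Ce^{Ct}/\sqrt n$. This proves the tightness claim in Condition~{\bf (1)}.

We now define
\[
Z_n=\sqrt n\int_0^\infty e^{-\lambda_nt}\xi_m(t)\,dt,\qquad\Phi=\int_0^\infty e^{-\lambda_nt}(P_tm-u_n)\,dt .
\]
By Fubini's theorem, $Z_n=\sqrt n\,\Phi(X_0)+N_n$. Here $N_n$ is the integral of $\sqrt n\,e^{-\lambda_ns}$ over $s\ge0$ against the martingale part of $\Phi(X_s)$. Let $N_n'$ be the same variable for the second copy. Put
\[
I_\ell=\int(\omega+\lambda)^{-\ell}\rho(d\omega),\qquad
v=\frac{I_1-\lambda I_2}{K\lambda}=\frac1{K\lambda}\int\frac{\omega}{(\omega+\lambda)^2}\rho(d\omega)>0.
\]

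\begin{lemma}\label{lem-clt}
The vector $(\sqrt n\,y(0),\sqrt n\,\Phi(X_0),N_n,N_n')$ converges in law to a centred Gaussian vector $(Y,V,N,N')$. The variables $(Y,V)$, $N$ and $N'$ are independent, $\Var N=\Var N'=v$, and
\[
\Var Y=I_0/K,\qquad\Cov(Y,V)=I_1/K,\qquad\Var V=I_2/K .
\]
\end{lemma}
\begin{proof}
Any linear combination of the four variables is the terminal value of one martingale. It runs through the negative times, then through the first copy, and then through the second. Cut all time integrals, including the one defining $\Phi$, at $\pm T$. By Lemma~\ref{lem-grad}, this changes the terminal value by $O(e^{-cT})$ in $L^2$.

By Lemma~\ref{lem-smooth}, the truncated martingale has jumps of size $O(n^{-1/2})$. Its predictable variation is a time integral of terms $n\Gamma(g)(X_s)$ with $[g]_1+[g]_2=O(1)$, up to errors $O(|y(s)|+1/n)$ due to the difference between the rates of $\cL$ and $\cL_{u_n}$. For such $g$, the product rule gives $[n\Gamma(g)]_1=O(1)$. By~\eqref{eq-poincare} and~\eqref{eq-obs}, each term is therefore $2n\cE(g,g)+o(1)$ in $L^1$. These numbers converge because $\rho_n$ does. The martingale central limit theorem applies, and we then let $T\to\infty$.

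The three stretches of the martingale are orthogonal, which gives the independence. The covariances of $(Y,V)$ follow from the definition of $\rho_n$. Finally, $\Var N=\lim n\cE(\Phi,\Phi)/\lambda_n=v$.
\end{proof}

By~\eqref{eq-lambda}, $I_0=1+\lambda I_1$. Given $V=x$, the variable $Y$ has mean $I_1x/I_2$ and a variance $s^2$ with
\[
1-Ks^2=1-I_0+I_1^2/I_2=I_1(I_1-\lambda I_2)/I_2>0.
\]
Hence $\expec[e^{KY^2/2};V\in dx]$ has a density proportional to
\[
\exp\Big(\frac{KI_1x^2}{2I_2(I_1-\lambda I_2)}-\frac{Kx^2}{2I_2}\Big)=e^{x^2/(2v)} .
\]
Since $Z=V+N$ and $Z'=V+N'$, Condition~{\bf (1)} follows from
\[
\int\exp\Big(\frac{x^2-(z-x)^2-(z'-x)^2}{2v}\Big)dx=\sqrt{2\pi v}\;e^{zz'/v}.
\]

\subsection{Condition (2): leaving the critical droplet}

Let $\zeta=n^{-1/2}\log^2n$. By Lemma~\ref{lem-smooth} and~\eqref{eq-B}, we can choose $C_0$ so that the functions $f_s=e^{-C_0s}BP_sm$ satisfy $[f_s]\le C$. With probability $1-o(1)$,
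\begin{equation}\label{eq-good}
|\xi_m(t)|\le\zeta\quad\text{and}\quad|\xi_{f_s}(t)|\le\zeta\qquad\text{for all }s,t\in[0,n].
\end{equation}
To see this, apply~\eqref{eq-noise} on a polynomially fine grid. With probability $1-o(1)$, each grid interval contains at most one update, which changes these quantities by $O(n^{-1/2})$. Between updates they are Lipschitz in $(s,t)$ with constants polynomial in $n$.

On the event~\eqref{eq-good}, inequality~\eqref{eq-obs} gives, for $q,s\le n$,
\[
|BP_qm(X_s)-k_n(q)|\le C\min\{e^{-q/4},e^{C_0q}(\|y\|_s+\zeta)\}.
\]
Insert this and~\eqref{eq-feedback} in~\eqref{eq-dynkin} with $f=m$. For $0\le t\le n$ we obtain
\[
y=k_n*y+\xi_m+g,\qquad|g(t)|\le C(\|y\|_t+\zeta)^{1+\alpha}.
\]
Let $z=w_n*y$. We have $|y(0)|\le\zeta$, and $y$ has jumps of size $2/n$. So Lemma~\ref{lem-volterra} and a continuity argument show that
\begin{equation}\label{eq-yz}
\|y\|_t\le C(\|z\|_t+\zeta)
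\end{equation}
as long as $\|z\|_t$ is below a small constant. The same lemma gives
\[
e^{-\lambda_nt}z(t)=\int_0^te^{-\lambda_ns}\big(\xi_m(s)+g(s)\big)\,ds .
\]

Put $R_n=1+\sqrt n\int_0^\infty e^{-\lambda_ns}|\xi_m(s)|\,ds$ and $x(t)=R_ne^{\lambda_nt}/\sqrt n$. Suppose that $x(t)$ is below a small constant and that $|z|\le2x$ on $[0,t]$. The bound on $g$ and~\eqref{eq-yz} then give
\begin{equation}\label{eq-growth}
\sqrt n\,\Big|e^{-\lambda_nt}z(t)-\int_0^te^{-\lambda_ns}\xi_m(s)\,ds\Big|\le CR_nx(t)^\alpha+C\sqrt n\,\zeta^{1+\alpha}.
\end{equation}
The last term tends to zero, so the right-hand side is at most $R_n/2$, and $|z(t)|\le\frac32x(t)$. By continuity, $|z|\le2x$, \eqref{eq-yz} and~\eqref{eq-growth} all hold for as long as $x(t)$ is below that constant.

By~\eqref{eq-noise}, $R_n$ is tight, and the contribution of $s\ge\log\log n$ to $R_n$ tends to zero in probability. By Lemma~\ref{lem-clt}, $1/|Z_n|$ is tight. By Lemma~\ref{lem-static}, \eqref{eq-poincare} and~\eqref{eq-duhamel}, $L(X_0)\to\nu^0$ in probability. It is therefore enough to prove the convergence in Condition~{\bf (2)} along a sequence of regular paths satisfying~\eqref{eq-good}, for which $R_n$ is bounded, this contribution tends to zero, $L(X_0)\to\nu^0$ and $Z_n\to Z\ne0$.

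Let $s_n=(2\lambda_n)^{-1}\log n$. Any subsequential limit of $L(X_{s_n+t})$ is an orbit in $\cK$. By~\eqref{eq-yz}, its magnetization is $m^0+O(e^{\lambda t})$ as $t\to-\infty$. By~\eqref{eq-growth}, its amplitude is $Z$. Proposition~\ref{prop-unique} now shows that
\[
L(X_{s_n+t})\to\nu^\star_{t+\lambda^{-1}\log(|Z|/c_\star)},
\]
locally uniformly in $t$. This is the claim for times within a bounded distance of $T_n$.

It remains to consider times $q_n\ge0$ with $s_n-q_n\to\infty$, where we must show that $L(X_{q_n})\to\nu^0$. If $q_n$ is bounded, this follows from $L(X_0)\to\nu^0$ and regularity. If $q_n\to\infty$, then by~\eqref{eq-yz} every limit orbit around $q_n$ has constant magnetization $m^0$. By Lemma~\ref{lem-closed} it is the constant orbit $\nu^0$. This proves Condition~{\bf (2)}.

\subsection{Condition (3): loss of memory in the minus phase}

Fix a small $\eta>0$ such that $m^-+3\eta<m_1$ and $M'<1$ on $\mathcal I=[m^--3\eta,m^-+3\eta]$.

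\begin{lemma}\label{lem-stable}
If $\eta$ and then $\delta$ are small enough, then uniformly in $\sigma\in W\cup\{\boxminus\}$, with probability $1-o(1)$, the path enters $W$ within a bounded time and before $\tau$, and from then on satisfies $|m(X_t)-m^-|\le\eta$ until time $3n^2$.
\end{lemma}
\begin{proof}
Let $(\nu_t)$ be an orbit in $\cK$, and suppose that $y=m(\nu_t)-m^-$ satisfies $\|y\|_0\le\eta$. By Lemmas~\ref{lem-response} and~\ref{lem-closed},
\[
\|y\|_0\le(M'(m^-)+C\eta^\alpha)\|y\|_0 .
\]
For small $\eta$ this forces $\|y\|_0=0$.

Suppose that no $\delta$ works for starting points in $W$. Then there is a sequence of regular paths with $L(X_0)\to\nu^-$ whose magnetization first leaves $[m^--\eta,m^-+\eta]$ at times $q_n\le3n^2$. Since $\nu^-$ is stationary, $q_n\to\infty$. A limit orbit around $q_n$ has $\|y\|_0=\eta$, a contradiction.

Finally, $L(\boxminus)S_t$ increases with $t$ and is dominated by $\nu^-$. Its limit is a stationary law in $\cK$, so it is $\nu^-$. By Lemma~\ref{lem-local}, the path from $\boxminus$ enters $W$ within a bounded time and before $\tau$.
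\end{proof}

Define $\Psi_n$ by $e^{n\Psi_n(a)}=\mu_n(e^{-Kn(m-a)^2/2})$, so that $\Psi_n'(a)=K(M_n(a)-a)$. Let $\varpi$ be the probability measure on $\mathcal I$ with density proportional to $e^{n\Psi_n}$, and let $\tilde\mu=\int\pi_a\,\varpi(da)$. The measure $\varpi$ concentrates at $m^-$, so $\tilde\mu(W)\to1$ by Lemma~\ref{lem-static}, \eqref{eq-poincare} and~\eqref{eq-duhamel}. Explicitly,
\begin{equation}\label{eq-tilde}
\tilde\mu(\sigma)=\mu^*(\sigma)\,\frac{e^{n\Psi_n(u_n)}}{\int_{\mathcal I}e^{n\Psi_n(a)}da}\int_{\mathcal I}e^{-Kn(m(\sigma)-a)^2/2}\,da .
\end{equation}
Substituting $a=U(b)$, we find
\[
\Psi_n(m^-)-\Psi_n(u_n)\to K\int_{m^-}^{m^0}(a-M(a))\,da=\beta\int_{b^-}^{b^0}(\hat h-h)\Big(\hat m'+\frac{\hat h'}r\Big)db=\Delta .
\]
So $\tilde\mu=e^{-\Delta n+o(n)}\mu^*$ uniformly on $W$.

The Glauber dynamics of $\tilde\mu$ mixes fast, by the decomposition argument of~\cite{BB}. We have $\Psi_n''\le-c$ on $\mathcal I$. By~\eqref{eq-poincare},
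\[
\Big|\frac{d}{da}\pi_a(f)\Big|^2=K^2n^2\Cov_{\pi_a}(f,m)^2\le Cn\Var_{\pi_a}f .
\]
The Poincar\'e inequality for the strongly log-concave measure $\varpi$ thus gives $\Var_\varpi(\pi_a(f))\le C\int\Var_{\pi_a}f\,\varpi(da)$. Using~\eqref{eq-poincare} again,
\[
\Var_{\tilde\mu}f\le C\int\Var_{\pi_a}f\,\varpi(da)\le C\,\tilde\mu(|\nabla f|^2).
\]
The single-site conditional probabilities of the $\pi_a$, and hence of $\tilde\mu$, are bounded below. The Glauber dynamics of $\tilde\mu$ therefore has spectral gap at least $c$. Since $\min\tilde\mu\ge e^{-Cn}$, it is within $o(1)$ of equilibrium at all times $t\ge n^2/2$, from any initial state.

The last integral in~\eqref{eq-tilde} is constant up to a factor $1+O(e^{-cn})$ when $|m(\sigma)-m^-|\le2\eta$. By Lemma~\ref{lem-stable}, the two Glauber dynamics can thus be coupled to agree from the entrance into $W$ until time $3n^2$, with probability $1-o(1)$. This proves Condition~{\bf (3)}. Theorem~\ref{thm-main} now follows from Proposition~\ref{prop-reduction}.

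\appendix
\section{From the conditions to the crossover}\label{apx}

Here we prove Proposition~\ref{prop-reduction} in a sequence of lemmas. Fix $T$, and take $\delta$ so small that $m<m(\nu^\downarrow_{T+1})$ on $W$. Let $W'=\{m\ge m_2\}$. A \emph{crossing} is a piece of path that starts on leaving $W$, does not return to $W$, and ends on reaching $W'$. The times $\tau$, $\tau'$ and $D$ make sense for each crossing.

Given $X_0$, run two independent copies of the dynamics, one forwards and one backwards in time. We keep the notation $\prob_\pi$ for this two-sided process. We write $\prob^*$ for the finite measure obtained when $X_0$ has distribution $\mu^*$. By reversibility, $\prob^*$ is stationary. For a set $E$ of crossings, let $\sN(E)$ be the $\prob^*$-mean number of crossings in $E$ that start during $[0,1]$, and let $|\sN|$ be the total mass. Let $\cR$ be the event that time zero lies in a crossing, and call that crossing $\gamma$. By stationarity, for any nonnegative function $G$ of a crossing and a time in it,
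\begin{equation}\label{eq-campbell}
\int\sN(d\gamma)\int G(\gamma,t)\,dt=\expec^*[G(\gamma,0);\cR].
\end{equation}

\begin{lemma}\label{lem-first}
The law of the first crossing from $\boxminus$ is within $o(1)$ of $\sN/|\sN|$ in total variation.
\end{lemma}
\begin{proof}
By Condition~{\bf (3)} and the Markov property at time $n^2$, the laws of the first crossing from the different $\sigma\in W\cup\{\boxminus\}$ are within $o(1)$ of each other. In the stationary process, crossings correspond one to one to the stopping times at which the path first returns to $W$ after a visit to $W'$. So $\sN/|\sN|$ is a mixture of these laws.
\end{proof}

\begin{lemma}\label{lem-dom}
For all $\eps\in(0,1)$ and all sets $E$ of crossings,
\[
\sN(E)\le C(\eps+1/n)+C\eps^{-1}\prob_\pi[\cR,\gamma\in E].
\]
In particular, $|\sN|$ is bounded.
\end{lemma}
\begin{proof}
Let $\ell(\gamma)$ be the time that $\gamma$ spends in the slab $|m-u_n|\le n^{-1/2}$. On this slab $\mu^*\le e^{K/2}\pi$. So~\eqref{eq-campbell} gives $\sN(E,\ell>\eps)\le e^{K/2}\eps^{-1}\prob_\pi[\cR,\gamma\in E]$.

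To bound $\sN(\ell\le\eps)$, let $g$ be $\sqrt n(m-u_n)$ truncated to $[-1,1]$. Its jumps are at most $2/\sqrt n$, and occur only from states with $|m-u_n|\le2n^{-1/2}$. These states have bounded $\mu^*$-measure. We use the forward--backward decomposition~\cite{LZ} on $[0,2\eps]$. Subtracting Dynkin's formula for the reversed process from that for the forward process cancels the drift. It leaves $2(g(X_t)-g(X_0))$ as the difference of increments of a forward and a backward martingale. For each of these martingales, the squared predictable variation has $\prob^*$-mean at most $C\eps^2$, and the sum of the fourth powers of the jumps has mean at most $C\eps/n$. By the Burkholder--Rosenthal inequality,
\[
\prob^*\Big[\sup_{t\le2\eps}|g(X_t)-g(X_0)|\ge1\Big]\le C(\eps^2+\eps/n).
\]

Now count the crossings with $\ell\le\eps$ whose last passage through the slab starts during $[0,\eps]$. Their mean number is $\eps\sN(\ell\le\eps)$. The first of them causes the event just bounded. Each further one requires at least $cn$ updates after the stopping time at which that event occurs, while at most $2\eps n$ updates are expected in the remaining time. Hence $\eps\sN(\ell\le\eps)\le C(\eps^2+\eps/n)$.
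\end{proof}

We apply Condition~{\bf (2)} to both halves of the path, with primes marking the backward half. Up to an event of vanishing $\prob_\pi$-probability, $\cR=\{Z_n>0>Z_n'\}$. On this event,
\begin{equation}\label{eq-times}
\tau=T_n+o(1),\qquad\tau'=-T_n'+o(1)
\end{equation}
in probability, since the magnetizations of the orbits are strictly monotone. By Condition~{\bf (1)}, $D\to\infty$ and the midpoint $(\tau+\tau')/2$ is tight.

\begin{lemma}[Duration]\label{lem-gumbel}
The mass $|\sN|$ has a positive limit. Under $\sN/|\sN|$, the variable $\lambda_nD-\log(c_\uparrow c_\downarrow n/v)$ converges to the standard Gumbel law.
\end{lemma}
\begin{proof}
Let $G$ be a bounded continuous function, and call the above variable $D^\circ$. Apply~\eqref{eq-campbell} with the unit time interval that follows the midpoint of the crossing. Crossings with $D<2$ are negligible by Lemma~\ref{lem-dom}. Hence
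\[
\int G(D^\circ)\,d\sN=\expec^*\big[G(D^\circ);\cR,\,-2\le\tau+\tau'\le0\big]+o(1).
\]
We first restrict the expectation to $|m(X_0)-u_n|\le Q/\sqrt n$. Let $\ell_Q$ be the time in that unit interval during which this bound fails. By~\eqref{eq-campbell}, the error is at most $\|G\|_\infty\int\ell_Q\,d\sN$. By the tightness in Condition~{\bf (1)} and of the midpoint, $\limsup_n\prob_\pi[\cR,\ell_Q>\eps]\to0$ as $Q\to\infty$, for each $\eps$. By Lemma~\ref{lem-dom}, the error vanishes when $n\to\infty$ and then $Q\to\infty$.

On the restricted event the density $\mu^*/\pi$ is bounded, so we can use Condition~{\bf (1)}. By~\eqref{eq-times},
\[
D^\circ=-\log\frac{|Z_nZ_n'|}{v}+o(1),\qquad\lambda(\tau+\tau')=\log\frac{c_\uparrow|Z_n'|}{c_\downarrow Z_n}+o(1).
\]
Letting $n\to\infty$ and then $Q\to\infty$, we see that $\int G(D^\circ)\,d\sN$ converges to
\[
c\int_0^\infty\!\!\int_0^\infty G\Big(-\log\frac{xx'}v\Big)\,\mathbf 1\Big\{-2\lambda\le\log\frac{c_\uparrow x'}{c_\downarrow x}\le0\Big\}\,e^{-xx'/v}\,dx\,dx' .
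\]
In the variables $p=xx'/v$ and $\log(x'/x)$, this equals $c\lambda v\int_0^\infty G(-\log p)e^{-p}\,dp$. Minus the logarithm of a standard exponential variable is a standard Gumbel variable.
\end{proof}

Lemmas~\ref{lem-first} and~\ref{lem-gumbel} give conclusion (ii).

For conclusion (i), let $E$ be the set of crossings that deviate by more than $\eps$ from the claimed curve during $[\tau'-T,\tau]$, or do not contain this interval. By Condition~{\bf (2)}, \eqref{eq-times}, the tightness of the midpoint and the choice of $\delta$, we have $\prob_\pi[\cR,\gamma\in E]\to0$. Lemmas~\ref{lem-dom} and~\ref{lem-gumbel} give $\sN(E)/|\sN|\to0$, and Lemma~\ref{lem-first} transfers this to the dynamics started from $\boxminus$. The interval $[\tau,\tau+T]$ is covered by the strong Markov property and Lemma~\ref{lem-local}.

The last lemma is conclusion (iii).

\begin{lemma}[Metastable time]
Under $\prob_\boxminus$, $n^{-1}\log\tau\to\Delta$ in probability.
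\end{lemma}
\begin{proof}
A path that starts in $W$ and has $\tau\le t$ begins a crossing during $[0,t]$. By Condition~{\bf (3)},
\[
\prob_\boxminus[\tau\le t]\le o(1)+e^{-\Delta n+o(n)}\,t\,|\sN| .
\]
This gives the lower bound on $\tau$.

For the upper bound, let
\[
q(\sigma)=\sum_{\sigma'}\pi(\sigma')\,\prob_{\sigma'}[\tau\le n]\,\prob_{\sigma'}[X_{2n^2}=\sigma].
\]
Since $\pi\le\mu^*$, reversibility gives $q(\sigma)\le\mu^*(\sigma)\prob_\sigma[\tau\le3n^2]$. By Conditions {\bf (1)} and {\bf (2)}, with probability at least $c$, the first of two copies started from $X_0\sim\pi$ reaches $W'$ by time $n$ and the second reaches $W$ by time $n$. Apply Condition~{\bf (3)} to the second copy when it enters $W$. This shows that $q\ge c\tilde\mu/2$ outside a set of $\tilde\mu$-measure $o(1)$. Hence $\prob_\sigma[\tau\le3n^2]\ge e^{-\Delta n+o(n)}$ on a set of $\tilde\mu$-measure $1-o(1)$. Using Condition~{\bf (3)} once more,
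\[
\prob_\boxminus[\tau\le4n^2]\ge e^{-\Delta n+o(n)} .
\]
The set $W'$ is increasing, so by monotonicity the same bound holds from every initial state. Applying it to successive intervals of length $4n^2$ completes the proof.
\end{proof}

\end{document}
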